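\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rmk}[theo]{Remark}
\newtheorem{assump}{Assumption}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ol}{\overline}
\newcommand{\vp}{\varphi}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\dv}{div}
\newcommand{\Step}[2]{\par\smallskip\noindent{\em Step #1. #2}\par\noindent}

\begin{document}
\title{\bf Terrace resolution for localised solutions\\ of heterogeneous reaction-diffusion equations in $\R^N$}
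\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the large time behaviour of the bounded, nonnegative solutions of $\partial_t u=\dv(A(x)\nabla u)+f(x,u)$ in $\R^N$ with localised initial data. The dimension, the dependence on $x$ and the type of the reaction are arbitrary, and invasion is not assumed. We prove that, seen from any sequence of points, the solution resolves into a terrace. Everything that moves is a front which increases in time, the fronts are stacked in the order in which they pass, none of them is undone later, and their nonzero platforms are semistable. The proof rests on a one-sided Lyapunov functional, which stays bounded even when the energy tends to $-\infty$. For invading solutions of periodic multistable equations, the terrace is finite and its platforms are stable periodic states. When such an equation is unbalanced and has no pinning, we classify all localised solutions. Each of them selects one stable state, spreads like one fixed increasing solution up to a bounded time shift, and leaves behind a bounded number of ground states. Along an increasing family of initial data, ground states occur for only finitely many parameters.
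\end{abstract}

\bigskip
\noindent\emph{Keywords.} Reaction-diffusion equation; Heterogeneous medium; Propagating terrace; Lyapunov functional; Ground state; Sharp threshold

\medskip
\noindent\emph{MSC 2020.} Primary: 35K57; Secondary: 35B40, 35B08.

\section{Introduction}\label{sec:intro}

We study the large time behaviour of solutions of
\begin{equation}\label{eq}
\partial_t u=\dv(A(x)\nabla u)+f(x,u),\qquad t>0,\ x\in\R^N.
\end{equation}
The matrix field $A$ is symmetric, uniformly elliptic and bounded in $C^{1,\alpha}(\R^N)$, for some $\alpha\in(0,1)$. The reaction satisfies $f(\cdot,0)\equiv0$. On each set $\R^N\times[0,M]$, it is uniformly $\alpha$-H\"older continuous in $x$, and $\partial_uf$ is bounded and uniformly continuous. These are our only standing hypotheses. We consider the following solutions.

\begin{defi}[Localised solution]\label{def:loc}
A bounded solution $u\geq0$ of \eqref{eq}, with initial datum $u_0$, is localised if one of the following holds:
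\begin{enumerate}[$(a)$]
\item $u_0\in L^2(\R^N)$;
\item $u_0\leq\eta$ outside a bounded set, where $\eta>0$ is such that the solution with constant initial datum $\eta$ tends to $0$ exponentially in $L^\infty(\R^N)$.
\end{enumerate}
\end{defi}

Compactly supported data are always covered. So are all data tending to $0$ at infinity, if the state $0$ is exponentially stable.

A localised solution may spread, so it has to be observed from moving positions. Let $t_n\to+\infty$ and $x_n\in\R^N$. Up to a subsequence, the coefficients $A(x_n+\cdot)$ and $f(x_n+\cdot,\cdot)$ converge locally uniformly and define a {\em limit equation}. By parabolic estimates, we may also assume that $u(t_n+t,x_n+x)$ converges in $C^{1,2}_{loc}(\R\times\R^N)$ to an entire solution of that equation. We call it a {\em limit solution} of $u$ along $(t_n,x_n)$.

\begin{defi}[Front]\label{def:front}
A front is a bounded entire solution $v\geq0$ of a limit equation such that $\partial_tv>0$ in $\R\times\R^N$. Its platforms are the steady states $v^\pm:=\lim_{t\to\pm\infty}v(t,\cdot)$.
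\end{defi}

No speed or shape is prescribed, since none can be expected in a general medium. The question we address is whether the limit solutions of $u$ are always organised as an ordered stack of fronts, that is, as a {\em terrace}.

Terraces go back to Fife and McLeod \cite{FM}. They are known to govern the Cauchy problem in two main situations. In dimension one, the zero number gives very general results for homogeneous and periodic equations \cite{DGM,GM,P20}; see also \cite{Risler} for a variational approach to homogeneous gradient systems. For the homogeneous equation in $\R^N$, reflection arguments apply to compactly supported data \cite{DM,DP}. Neither tool is available when $N\geq2$ and the coefficients depend on $x$.

In that case, the closest work is that of Giletti and Rossi \cite{GR20,GR}, which is our starting point. For periodic multistable equations, they construct a terrace of pulsating fronts in each direction, and prove its uniqueness when the speeds do not vanish. Under a further structural hypothesis, they obtain the spreading shapes of the compactly supported solutions which invade. This locates the transitions up to an error $o(t)$, but does not describe the solution inside them. For periodic bistable and ignition equations, Guo, Hamel and Rossi \cite{GHR} show that pulsating fronts occur among the limit solutions of invading solutions; see also the survey \cite{Rossi}. These results do not cover solutions which fail to invade, whose behaviour can be quite rich \cite{DR}. Finally, monotonicity at large times was proved by Zlato\v s \cite{Z17} for reactions of ignition or weak Allee type, and by Grenier and Hamel \cite{GH} for a class of Fisher-KPP equations. Their proofs depend on the specific form of $f$.

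Equation \eqref{eq} is formally the gradient flow of the energy
\begin{equation}\label{energy}
E(z):=\int_{\R^N}\cE[z],\qquad \cE[z]:=\frac12A\nabla z\cdot\nabla z-F(x,z),\qquad F(x,s):=\int_0^sf(x,\xi)\,d\xi .
\end{equation}
However, $E(u(t,\cdot))$ typically tends to $-\infty$ when $u$ spreads, and the local energy estimates of \cite{GS} are effective only for $N\leq2$. We use instead the energy that can be released by {\em lowering} the solution, namely
$$E(u(t,\cdot))-\inf\big\{E(z)\ :\ 0\leq z\leq u(t,\cdot)\big\}.$$
This quantity is nonnegative. We show that it is nonincreasing in time, and that it controls all the energy dissipated by motions which are reversed later. From this we derive the terrace structure in every medium and every dimension.

\section{Statement of the main results}\label{sec:results}

We need two variational notions. For a limit equation, they refer to the limit coefficients. A steady state $V$ is {\em semistable} if
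$$Q_V(\psi):=\int_{\R^N}\big(A\nabla\psi\cdot\nabla\psi-\partial_uf(x,V)\psi^2\big)\geq0\qquad\text{for all }\psi\in C_c^\infty(\R^N),$$
and {\em unstable} otherwise. Given a $C^1$ function $V\geq0$, we call $\psi$ {\em admissible} if it is Lipschitz continuous, compactly supported and $0\leq\psi\leq V$. We then set
$$G(V,\psi):=\int_{\R^N}\big(\cE[V]-\cE[V-\psi]\big).$$
We say that $V$ is {\em minimal from below} if $G(V,\psi)\leq0$ for every admissible $\psi$.

\subsection{Arbitrary media}

Our first result needs no hypothesis other than the standing ones.

\begin{theo}[Terrace resolution]\label{th:terrace}
Let $u$ be a localised solution and $(x_n)$ be any sequence in $\R^N$. Up to a subsequence, there are an at most countable set $J$ and, for each $j\in J$, times $t_n^j\to+\infty$ with the following properties.
\begin{enumerate}[$(i)$]
\item The functions $u(t_n^j+\cdot,x_n+\cdot)$ converge to a front $v_j$.
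\item For $i\neq j$, the difference $t_n^j-t_n^i$ tends to $+\infty$ or to $-\infty$. In the first case $v_i^+\leq v_j^-$. More generally,
$$s_n-t_n^i\to+\infty\quad\implies\quad\liminf_{n\to\infty}u(s_n,x_n+x)\geq v_i^+(x)\quad\text{for all }x\in\R^N.$$
\item If, along a further subsequence, $s_n\to+\infty$ and $|s_n-t_n^j|\to+\infty$ for every $j\in J$, then any limit solution along $(s_n,x_n)$ is a steady state.
\item Every profile $v_j(t,\cdot)$ is minimal from below. Every nonzero platform $v_j^\pm$ is minimal from below and semistable.
\end{enumerate}
\end{theo}

Thus a localised solution cannot produce, in the long run, a travelling pulse, a receding front, a time-periodic pattern, or a front invading an unstable state other than $0$. The first step of the proof is the following estimate. We write $a^-:=\max\{-a,0\}$, and we let $L$ be the supremum of $|\partial_uf|$ on $\R^N\times[0,\sup u]$.

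\begin{theo}[Asymptotic monotonicity]\label{th:mono}
Any localised solution satisfies
\begin{equation}\label{mono}
\int_1^{\infty}\|(\partial_tu)^-(t,\cdot)\|_{L^\infty(\R^N)}^2\,dt<+\infty,\qquad
\lim_{t\to+\infty}\|(\partial_tu)^-(t,\cdot)\|_{L^\infty(\R^N)}=0,
\end{equation}
as well as
\begin{equation}\label{locdiss}
\sup_{x\in\R^N}\int_1^\infty|\partial_tu(t,x)|^2\,dt<+\infty .
\end{equation}
If $u_0\in L^2(\R^N)$, then moreover
\begin{equation}\label{explicit}
\int_1^\infty\!\!\int_{\R^N}\big((\partial_tu)^-\big)^2\leq\Big(L+\frac12\Big)e^{2L}\,\|u_0\|_{L^2}^2 .
\end{equation}
\end{theo}

\begin{rmk}
If $(x_n)$ is bounded, then $J$ is empty by \eqref{locdiss}, and all limit solutions are stationary. The content of Theorem \ref{th:terrace} lies in the unbounded sequences, which follow the propagation. We do not claim in general that consecutive fronts share a platform, because the equation may have continua of steady states.
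\end{rmk}

\subsection{Periodic multistable equations: invading solutions}

We now turn to the setting of \cite{GR}. Periodic means $\Z^N$-periodic in $x$. A periodic steady state is linearly stable (resp.\ linearly unstable) if the periodic principal eigenvalue of the linearised operator is negative (resp.\ positive). This operator is self-adjoint, so linear instability is the same as instability in the sense above.

\begin{assump}\label{ass:multi}
The terms $A$ and $f$ are periodic. The state $0$ and a periodic steady state $\ol p>0$ are linearly stable. Each periodic steady state between them is linearly stable or linearly unstable.
\end{assump}

We denote by $\cS$ the set of linearly stable periodic states $q$ with $0\leq q\leq\ol p$. It is finite, and each of its elements attracts exponentially an $L^\infty$-neighbourhood \cite[Lemma 3.1 and Proposition 3.2]{GR}. The elements of $\cS$ may intersect each other.

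\begin{theo}\label{th:invading}
Under Assumption \ref{ass:multi}, let $u$ have a compactly supported initial datum $0\leq u_0\leq\ol p$, and suppose that $u(t,\cdot)\to\ol p$ locally uniformly as $t\to+\infty$.
\begin{enumerate}[$(i)$]
\item Let $k_n\in\Z^N$ satisfy $|k_n|\to\infty$. Up to a subsequence, there are states $0=q_0<q_1<\dots<q_K=\ol p$ in $\cS$, fronts $v_1,\dots,v_K$ with $v_j^-=q_{j-1}$ and $v_j^+=q_j$, and times $t_n^j\to+\infty$ with $t_n^{j+1}-t_n^j\to+\infty$, such that for every $R>0$
$$\lim_{n\to\infty}\ \sup_{t\geq0,\ |x|\leq R}\Big|u(t,k_n+x)-\sum_{j=1}^K\big(v_j(t-t_n^j,x)-q_{j-1}(x)\big)\Big|=0 .$$
\item For all $\eps,R>0$ there are $\sigma,T>0$ such that $\partial_tu(t,x)\geq\sigma$ whenever
$$t\geq T\qquad\text{and}\qquad\min_{q\in\cS}\|u(t,\cdot)-q\|_{L^\infty(B_R(x))}\geq\eps .$$
\end{enumerate}
\end{theo}

The result holds along every sequence of points. It therefore includes the directions in which a Wulff shape has a corner, and those in which the platforms of the planar terrace change.

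\subsection{Periodic multistable equations: all localised solutions}

Our last result removes the invasion hypothesis, for equations which have no pinning and are unbalanced.

\begin{assump}\label{ass:nopin}
Assumption \ref{ass:multi} holds and, in addition:
\begin{itemize}
\item every non-periodic steady state between $0$ and $\ol p$ is unstable;
\item the energy per cell, $\ol E(q):=\int_{(0,1)^N}\cE[q]$, takes distinct values at distinct elements of $\cS$.
\end{itemize}
\end{assump}

This holds in every dimension for nondegenerate, unbalanced, homogeneous multistable equations and for their small periodic perturbations, see Proposition \ref{pro:examples}. A {\em ground state above} $p\in\cS$ is a steady state $V>p$ such that $V(x)-p(x)\to0$ as $|x|\to\infty$.

\begin{theo}[Classification]\label{th:class}
Under Assumption \ref{ass:nopin}, let $0\leq u\leq\ol p$ be a localised solution. Then $u$ selects a state $p\in\cS$, in the following sense. There are a solution $U$ and a constant $c>0$, both depending only on the equation and on $p$, such that:
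\begin{enumerate}[$(i)$]
\item $U$ has a compactly supported initial datum, is nondecreasing in time and converges locally uniformly to $p$. For some $\tau>0$, one has $u(t,\cdot)\geq U(t-\tau,\cdot)$ for all $t\geq\tau$, and
$$\limsup_{t\to+\infty}\ \sup_{|x|\geq ct}\big(u(t,x)-U(t+\tau,x)\big)\leq0 .$$
\item Every sequence $t_n\to+\infty$ has a subsequence along which
$$\sup_{|x|\leq ct_n}\Big|u(t_n,x)-p(x)-\sum_{i=1}^I(V_i-p)(x-k_n^i)\Big|\to0 .$$
Here the $V_i$ are ground states above $p$, and $I\geq0$ is bounded by a constant depending only on $u$. The points $k_n^i\in\Z^N$ satisfy $|k_n^i|=o(t_n)$ and $|k_n^i-k_n^l|\to\infty$ for $i\neq l$.
\item If another localised solution $\hat u\not\equiv u$, with $u\leq\hat u\leq\ol p$, selects the same state $p$, then $u$ carries no ground state:
$$\lim_{t\to+\infty}\ \sup_{|x|\leq ct}|u(t,x)-p(x)|=0 .$$
\end{enumerate}
\end{theo}

\begin{rmk}
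We point out three consequences.
\begin{enumerate}
\item If $p\not\equiv0$, then $U$ is an invading solution of the equation restricted to $[0,p]$. Hence Theorem \ref{th:invading} applies to $U$, and so do the spreading results of \cite{GR} under their structural hypotheses. By $(i)$ and $(ii)$, any spreading shape of $U$ is also that of every localised solution which selects $p$, outside a ball of radius $o(t)$.
\item In a strictly increasing family of localised data, $(iii)$ shows that for each $p\in\cS$ at most one datum selects $p$ and produces ground states. So all thresholds are sharp. In the bistable case, all solutions of the family but at most one either tend to $0$ uniformly or invade.
\item The theorem covers homogeneous equations with data which merely tend to $0$ at infinity, with no symmetry. For such equations, thresholds and convergence to ground states were studied in \cite{Z06,DM10} in dimension one, in \cite{DP,FP,P11} for compactly supported data, and in \cite{MZ,Prad} for radial data. See also \cite{Restrepo} for convergence to a ground state from more general data.
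\end{enumerate}
\end{rmk}

\paragraph{Plan of the paper.}
Section \ref{sec:lyap} introduces the one-sided Lyapunov functional and proves Theorem \ref{th:mono}. In Section \ref{sec:terrace} we deduce Theorem \ref{th:terrace}. Sections \ref{sec:invading} and \ref{sec:class} contain the proofs of Theorems \ref{th:invading} and \ref{th:class}. In Section \ref{sec:discussion} we explain the role of the hypotheses, give examples, and list the questions that we do not settle.

\section{A one-sided Lyapunov functional}\label{sec:lyap}

We write $\cA:=\dv(A\nabla\,\cdot\,)$, and $\wedge$, $\vee$ for the minimum and the maximum. The letter $C$ denotes constants which may change from line to line. By Schauder estimates, a bounded solution and its derivatives $\partial_t$, $\nabla$, $D^2$ are bounded and uniformly H\"older continuous for $t$ away from $0$.

Two properties of the energy density are used. For Lipschitz functions $y$, $z$ and $y+d$ with values in $[0,\sup u]$, one has almost everywhere
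\begin{align}
\cE[y\wedge z]+\cE[y\vee z]&=\cE[y]+\cE[z],\label{lattice}\\
\cE[y+d]-\cE[y]&\geq A\nabla y\cdot\nabla d-f(x,y)d-\frac L2d^2.\label{semiconvex}
\end{align}
The use of \eqref{lattice} is classical in the theory of minimal solutions \cite{Moser}. It is also known that a monotone family of solutions has minimising properties \cite{AAC,White}. Here the argument runs in the other direction: we start from a solution with no monotonicity, and we bound its failure to be monotone.

\subsection{Preliminaries}

\begin{lem}\label{lem:basic}
The following hold for \eqref{eq} and for its limit equations.
\begin{enumerate}[$(i)$]
\item If $V>0$ is an unstable steady state, then $G(V,\psi)>0$ for some admissible $\psi<V$.
\item Let $V_n\geq0$ converge to $V>0$ in $C^1_{loc}$, the coefficients converging as well. If $\psi<V$ is admissible for $V$, then it is admissible for $V_n$ for large $n$, and $G(V_n,\psi)\to G(V,\psi)$. In particular $\sup_\psi G(V,\psi)\leq\liminf_n\sup_\psi G(V_n,\psi)$.
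\item The limit as $t\to+\infty$ of a bounded solution which is strictly increasing in time is semistable.
\end{enumerate}
\end{lem}

\begin{proof}
For $(i)$, take $\phi$ with $Q_V(\phi)<0$ and note that $G(V,\eps|\phi|)=-\frac{\eps^2}2Q_V(\phi)+o(\eps^2)$. The first part of $(ii)$ is clear. The second follows by applying it to $\theta\psi$ and letting $\theta\nearrow1$.

For $(iii)$, suppose that the limit $W$ is unstable. Then $\cA+\partial_uf(x,W)$ has a positive principal Dirichlet eigenvalue in some ball. Let $\phi$ be the positive eigenfunction, extended by $0$. For small $\eps>0$, the function $W-\eps\phi$ is a supersolution which lies above the solution at a given time. This prevents convergence to $W$.
\end{proof}

The next lemma reduces both cases of Definition \ref{def:loc} to a problem with finite energy.

\begin{lem}\label{lem:split}
A localised solution can be written as $u=w+r$, with $w,r\geq0$, where:
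\begin{enumerate}[$(i)$]
\item $r$, $\partial_tr$, $\nabla r$ and $D^2r$ tend to $0$ exponentially as $t\to+\infty$, uniformly in $x$;
\item $w\in C((0,\infty);H^1(\R^N))$ and $\partial_tw\in L^2_{loc}((0,\infty);L^2(\R^N))$; moreover $w(t,x)\to0$ as $|x|\to\infty$, locally uniformly in $t>0$;
\item $\partial_tw=\cA w+f(x,w)+g$ with $g\in L^2((0,\infty)\times\R^N)$.
\end{enumerate}
\end{lem}

\begin{proof}
In case $(a)$ we take $r=g=0$. In case $(b)$ we let $r$ be the solution with initial datum $u_0\wedge\eta$. It decays exponentially by comparison, and so do its derivatives by interpolation.

In both cases $w(0,\cdot)\in L^2$ and $|\partial_tw-\cA w|\leq Lw$. The first two assertions of $(ii)$ follow from the $L^2$ theory of linear parabolic equations. The third one follows from them, because $\nabla w$ is bounded.

It remains to prove $(iii)$ in case $(b)$. Since $w(0,\cdot)$ has compact support, comparison with $C\exp(\gamma t-\sqrt{1+|x|^2})$ gives $w\leq Ce^{\gamma t-|x|}$ for some $\gamma>0$. The function $g=f(x,w+r)-f(x,r)-f(x,w)$ satisfies $|g|\leq2L(w\wedge r)$. As $r\leq Ce^{-\mu t}$ for some $\mu>0$, we get for $\theta\in(0,1)$
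$$g^2\leq Cr^{2-\theta}w^\theta\leq Ce^{-((2-\theta)\mu-\theta\gamma)t-\theta|x|}.$$
This is integrable when $\theta$ is small.
\end{proof}

Note that $u$ and $w$ have the same limit solutions. From now on we write $w(t)$ for $w(t,\cdot)$.

\subsection{The dissipation inequality}

For $t>0$, let $\cZ(t)$ be the set of Lipschitz functions $z\in H^1(\R^N)$ with $0\leq z\leq w(t)$, and define
$$\Phi(t):=E(w(t))-\inf_{z\in\cZ(t)}E(z).$$
Since $w(t)\in\cZ(t)$ and $|F(x,s)|\leq Ls^2/2$, we have
\begin{equation}\label{Phibound}
0\leq\Phi(t)\leq\int_{\R^N}\Big(\frac12A\nabla w(t)\cdot\nabla w(t)+Lw(t)^2\Big)<+\infty .
\end{equation}
The whole paper rests on the next inequality, which compares $w$ with its minimum over the future.

\begin{prop}\label{pro:key}
Let $0<a<T$ and $z\in\cZ(T)$. Set
$$m(t,x):=z(x)\wedge\min_{t\leq s\leq T}w(s,x),\qquad D:=\{(t,x)\in(a,T)\times\R^N\ :\ w(t,x)>m(t,x)\}.$$
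Then
\begin{equation}\label{key}
E(w(T))-E(z)+\iint_D\partial_tw\,(\partial_tw-g)\leq\Phi(a).
\end{equation}
\end{prop}

\begin{proof}
The function $m$ is Lipschitz continuous on $[a,T]\times\R^N$ and nondecreasing in $t$. In the open set $D$ it is locally independent of $t$, and outside $D$ it coincides with $w$. Therefore, almost everywhere,
\begin{equation}\label{mt}
\partial_tm=0\ \text{ in }D,\qquad\partial_tm=\partial_tw\ \text{ outside }D.
\end{equation}
Fix $0\leq\zeta\in C_c^\infty(\R^N)$ and set
$$E_\zeta(y):=\int\zeta\,\cE[y],\qquad\Theta:=\zeta\big(\cA w+f(x,w)\big)+A\nabla w\cdot\nabla\zeta .$$
The function $\Theta$ is continuous and compactly supported in $x$. The usual local energy identity reads
\begin{equation}\label{Ew}
E_\zeta(w(T))-E_\zeta(w(a))=-\int_a^T\!\!\int\Theta\,\partial_tw .
\end{equation}

\Step{1}{An energy inequality for $m$.}
We claim that
\begin{equation}\label{Em}
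E_\zeta(z)-E_\zeta(m(a))\geq-\int_a^T\!\!\int\Theta\,\partial_tm .
\end{equation}
For an integer $n\geq1$, let $h=(T-a)/n$, $t_j=a+jh$ and $w_j=w(t_j)$. Define backwards
$$m_n:=z,\qquad m_j:=w_j\wedge m_{j+1}\quad(0\leq j<n).$$
The increment $d_j:=m_{j+1}-m_j$ equals $(m_{j+1}-w_j)\vee0$. Since $m_{j+1}\leq w_{j+1}$, it satisfies $0\leq d_j\leq Ch$. Moreover $w_j\vee m_{j+1}=w_j+d_j$. Thus \eqref{lattice} and \eqref{semiconvex} give
$$\cE[m_{j+1}]-\cE[m_j]=\cE[w_j+d_j]-\cE[w_j]\geq A\nabla w_j\cdot\nabla d_j-f(x,w_j)d_j-Ch^2 .$$
We multiply by $\zeta$, integrate by parts and sum over $j$:
\begin{equation}\label{discrete}
E_\zeta(z)-E_\zeta(m_0)\geq-\sum_{j=0}^{n-1}\int\Theta(t_j,x)\,d_j(x)\,dx-Ch .
\end{equation}

Now let $n\to\infty$. We have $|m_j-m(t_j)|\leq Ch$. So the functions obtained by interpolating the $m_j$ linearly in time converge uniformly to $m$. Their time derivatives $d_j/h$ are bounded, hence converge weakly-$*$ to $\partial_tm$. It follows that the right-hand side of \eqref{discrete} tends to that of \eqref{Em}. On the left, the functions $m_0$ are uniformly Lipschitz and converge uniformly to $m(a)$, so that $E_\zeta(m(a))\leq\liminf_nE_\zeta(m_0)$. This proves \eqref{Em}.

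\Step{2}{Conclusion.}
Subtracting \eqref{Em} from \eqref{Ew} and using \eqref{mt}, we find
$$E_\zeta(w(T))-E_\zeta(z)+\iint_D\partial_tw\,\big(\zeta(\partial_tw-g)+A\nabla w\cdot\nabla\zeta\big)\leq E_\zeta(w(a))-E_\zeta(m(a)).$$
Let $\zeta$ increase to $1$, with $\|\nabla\zeta\|_\infty\to0$. The functions $\partial_tw$, $\nabla w$ and $g$ belong to $L^2((a,T)\times\R^N)$, so the left-hand side converges to that of \eqref{key}. In particular $E_\zeta(m(a))$ stays bounded from above. As $0\leq m(a)\leq w(a)$, this shows that $m(a)\in\cZ(a)$. The right-hand side then converges to $E(w(a))-E(m(a))\leq\Phi(a)$.
\end{proof}

By Young's inequality, \eqref{key} implies
\begin{equation}\label{key2}
E(w(T))-E(z)+\frac12\iint_D|\partial_tw|^2\leq\Phi(a)+\frac12\int_a^T\!\!\int g^2 .
\end{equation}
We draw two consequences. First, taking the supremum over $z$ shows that $\Phi(t)+\frac12\int_t^\infty\!\int g^2$ is nonincreasing. Hence
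\begin{equation}\label{Philimit}
\Phi_\infty:=\lim_{t\to+\infty}\Phi(t)\quad\text{exists in }[0,+\infty).
\end{equation}
Second, set
$$m_\infty(t,x):=\inf_{s\geq t}w(s,x),\qquad D_\infty:=\{(t,x)\ :\ t>1/2,\ w(t,x)>m_\infty(t,x)\}.$$
For $a=1/2$ and $z=w(T)$, the sets $D$ increase to $D_\infty$ as $T\to+\infty$. Therefore
\begin{equation}\label{undone}
\iint_{D_\infty}|\partial_tw|^2<+\infty .
\end{equation}

\subsection{Asymptotic monotonicity}

\begin{proof}[Proof of Theorem \ref{th:mono}]
The function $\partial_tu$ is a weak solution of the linearised equation. So both $y=(\partial_tu)^-$ and $y=|\partial_tu|$ satisfy $\partial_ty-\cA y\leq Ly$ weakly. The local maximum principle gives
\begin{equation}\label{moser}
y(t,x)^2\leq C\int_{t-1/2}^t\int_{B_1(x)}y^2\qquad\text{for all }t\geq1,\ x\in\R^N.
\end{equation}

If $t>1/2$ and $\partial_tw(t,x)<0$, then $(t,x)\in D_\infty$. Hence $(\partial_tu)^-\leq|\partial_tw|\mathbf{1}_{D_\infty}+|\partial_tr|$. The first part of \eqref{mono} now follows from \eqref{undone}, \eqref{moser} and the decay of $\partial_tr$. The second part follows from the first, because $\partial_tu$ is uniformly continuous.

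Next, fix $x$. The function $m_\infty(\cdot,x)$ is Lipschitz and nondecreasing, with values in $[0,\sup u]$. Its derivative equals $\partial_tw$ at almost every $t>1/2$ such that $(t,x)\notin D_\infty$. Thus
$$\int_{\{t>1/2\,:\,(t,x)\notin D_\infty\}}|\partial_tw|^2\,dt\leq C\int_{1/2}^\infty\partial_tm_\infty\,dt\leq C\sup u .$$
Together with \eqref{undone}, this bounds $\int_{1/2}^\infty\int_{B_1(x)}|\partial_tu|^2$ independently of $x$. Then \eqref{moser} yields \eqref{locdiss}.

Finally, let $u_0\in L^2$, so that $w=u$ and $g=0$. Testing \eqref{eq} with $u$ gives
$$\int_0^1\!\!\int A\nabla u\cdot\nabla u\leq\frac12e^{2L}\|u_0\|_{L^2}^2,\qquad\|u(t)\|_{L^2}\leq e^{Lt}\|u_0\|_{L^2}.$$
By \eqref{Phibound}, there is $a\in(1/2,1)$ with $\Phi(a)\leq(L+\frac12)e^{2L}\|u_0\|_{L^2}^2$. We obtain \eqref{explicit} from \eqref{key}, taking $z=u(T)$ and letting $T\to+\infty$.
\end{proof}

\section{Resolution into a terrace}\label{sec:terrace}

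In this section $u$ is any localised solution. We prove three properties of its limit solutions, and then extract the terrace.

\subsection{Properties of the limit solutions}

\begin{lem}\label{lem:dicho}
Every limit solution of $u$ is a steady state or a front.
\end{lem}

\begin{proof}
By \eqref{mono}, a limit solution $v$ satisfies $\partial_tv\geq0$. If $\partial_tv$ vanishes at some $(t_0,x_0)$, then it vanishes for all $t\leq t_0$ by the strong maximum principle. Hence $v$ is stationary, by uniqueness for the Cauchy problem.
\end{proof}

Fronts are positive. By the strong maximum principle, so are all nonnegative steady states other than $0$.

\begin{lem}\label{lem:irrev}
Let the limit solution $v$ along $(t_n,x_n)$ be a front. If $s_n-t_n\to+\infty$, then
$$\liminf_{n\to\infty}u(s_n,x_n+x)\geq v^+(x)\qquad\text{for all }x\in\R^N.$$
\end{lem}

\begin{proof}
Let $P\subset\R\times\R^N$ be a compact cylinder and $P_n:=P+(t_n,x_n)$. For large $n$, the function $\partial_tw$ is bounded from below on $P_n$ by a positive constant. So \eqref{undone} implies $|D_\infty\cap P_n|\to0$. The function $w-m_\infty$ is Lipschitz and vanishes outside $D_\infty$, hence it tends to $0$ uniformly on $P_n$. Consequently, for any $(t,x)$,
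$$\liminf_{n\to\infty}w(s_n,x_n+x)\geq\lim_{n\to\infty}m_\infty(t_n+t,x_n+x)=v(t,x).$$
We conclude by letting $t\to+\infty$.
\end{proof}

The limit $\Phi_\infty$ may be positive, for instance if $u$ converges to a ground state. The next lemma shows that fronts carry no part of it.

\begin{lem}\label{lem:min}
Let $v$ be a limit solution of $u$, let $t\in\R$, and let $\psi$ be admissible for $v(t)$. Then $G(v(t),\psi)\leq\Phi_\infty$. If $v$ is a front, then $G(v(t),\psi)\leq0$.
\end{lem}

\begin{proof}
Let $v$ be the limit along $(t_n,x_n)$. We may assume that $t=0$, $v>0$ and $\psi<v(0)$. Set
$$W_n:=w(t_n),\qquad y_n:=W_n-\psi(\cdot-x_n).$$
For large $n$ we have $y_n\in\cZ(t_n)$, and $E(W_n)-E(y_n)\to G(v(0),\psi)$. This gives the first assertion.

Suppose now that $v$ is a front. Choose $z_n\in\cZ(t_n)$ such that
$$E(W_n)-E(z_n)\geq\Phi(t_n)-\frac1n .$$
Apply \eqref{key2} with $a=t_n-1$, $T=t_n$ and $z=z_n$, and call $D_n$ the corresponding set. By \eqref{Philimit}, we get $\iint_{D_n}|\partial_tw|^2\to0$.

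Let $B$ be a ball containing the support of $\psi$. For large $n$, the function $\partial_tw$ is bounded from below by a positive constant on $P_n:=(t_n-1,t_n)\times(x_n+B)$. Hence $|D_n\cap P_n|\to0$. On the other hand, $D_n$ contains all points of $P_n$ at which $w(t,x)>z_n(x)$. For fixed $x$, the set of such times has measure at least $\min\{1,(W_n-z_n)(x)/C\}$, because $|\partial_tw|\leq C$. We deduce that
$$\int_{x_n+B}(W_n-z_n)\to0 .$$

Now $z_n\vee y_n=W_n-\rho_n$, where $\rho_n:=(W_n-z_n)\wedge\psi(\cdot-x_n)$ is supported in $x_n+B$. By \eqref{semiconvex} and an integration by parts,
$$E(W_n)-E(z_n\vee y_n)\leq-\int\rho_n\big(\cA W_n+f(x,W_n)\big)+\frac L2\int\rho_n^2\leq C\int\rho_n\to0 .$$
Since $z_n\wedge y_n\in\cZ(t_n)$, the identity \eqref{lattice} finally gives
\begin{align*}
E(W_n)-E(y_n)&=\big[E(W_n)-E(z_n\wedge y_n)\big]-\big[E(W_n)-E(z_n)\big]+\big[E(W_n)-E(z_n\vee y_n)\big]\\
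&\leq\Phi(t_n)-\Big(\Phi(t_n)-\frac1n\Big)+o(1).
\end{align*}
The right-hand side tends to $0$, which ends the proof.
\end{proof}

\subsection{Extraction of the terrace}

\begin{proof}[Proof of Theorem \ref{th:terrace}]
We may assume that the coefficients converge along $(x_n)$. Let $i\geq1$ be an integer. By \eqref{locdiss} and the uniform continuity of $\partial_tu$, the set
$$\{t\geq1\ :\ |\partial_tu(t,x_n)|\geq1/i\}$$
is covered by $K_i$ intervals of length $2$, with $K_i$ independent of $n$. Call their centres $s_n^{i,l}\geq1$, for $1\leq l\leq K_i$. This defines countably many sequences indexed by $n$.

After a diagonal extraction, each of these sequences, and each difference of two of them, has a limit in $[-\infty,+\infty]$. We may also assume that $u(s_n^{i,l}+\cdot,x_n+\cdot)$ converges whenever $s_n^{i,l}\to+\infty$. We keep only the sequences which tend to $+\infty$ and whose limit solution is a front. Two of them are declared equivalent if their difference is bounded. Let $(t_n^j)$, $j\in J$, be representatives of the equivalence classes.

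Property $(i)$ holds by construction, and $(ii)$ follows from Lemma \ref{lem:irrev}.

For $(iii)$, suppose that a limit solution along $(s_n,x_n)$ is not stationary. It is a front by Lemma \ref{lem:dicho}, so $\partial_tu(s_n,x_n)\geq1/i$ for some $i$ and infinitely many $n$. Along a further subsequence, $|s_n-s_n^{i,l}|\leq1$ for a fixed $l$. Then $s_n^{i,l}\to+\infty$, and its limit solution is a time translate of this front. So $(s_n^{i,l})$ is one of the sequences that we kept. This contradicts $|s_n-t_n^j|\to+\infty$ for all $j$.

Lastly, the profiles $v_j(t)$ are minimal from below by Lemma \ref{lem:min}. So are the nonzero platforms, by Lemma \ref{lem:basic}$(ii)$. They are then semistable by Lemma \ref{lem:basic}$(i)$. This proves $(iv)$.
\end{proof}

\section{Invading solutions under Assumption \ref{ass:multi}}\label{sec:invading}

In the periodic case, we denote by $\Omega(u)$ the set of limit solutions along sequences $(t_n,k_n)$ with $k_n\in\Z^N$. Its elements solve the original equation. It is compact for locally uniform convergence, and invariant under translations in $\R\times\Z^N$. In particular, it contains the platforms of its fronts.

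\begin{lem}\label{lem:stat}
Under the hypotheses of Theorem \ref{th:invading}, every steady state in $\Omega(u)$ belongs to $\cS$.
\end{lem}

\begin{proof}
We first compare two time slices of $u$ through Gaussian bounds, as in \cite{GH}. By \cite{Aronson}, the heat kernel $H$ of $\cA$ satisfies, for some $\Lambda\geq1$,
$$\Lambda^{-1}t^{-N/2}e^{-\Lambda|x-y|^2/t}\leq H(t,x,y)\leq\Lambda t^{-N/2}e^{-|x-y|^2/(\Lambda t)}.$$
Let $k\in\Z^N$ with $|k|\leq1$. Since $|f(x,u)|\leq Lu$ and $u_0$ has compact support, $u(1,x+k)\leq Ce^{-|x|^2/(2\Lambda)}$. With $s=8\Lambda^2$, the invasion hypothesis gives, for all large $T$,
$$u(T,x)\geq e^{-Ls}\int_{B_1}H(s,x,y)\,u(T-s,y)\,dy\geq C^{-1}e^{-|x|^2/(4\Lambda)},$$
where $C$ does not depend on $T$. So $u(T,x)\geq u(1,x+k)$ outside a ball which does not depend on $T$. The same holds inside this ball for large $T$, because $u(1,\cdot)<\ol p$.

By comparison, $u(t+T-1,x)\geq u(t,x+k)$ for all $t\geq1$. Any steady state $q\in\Omega(u)$ therefore satisfies $q\geq q(\cdot+k)$ for all $|k|\leq1$. Hence $q$ is periodic.

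Suppose that $q\notin\cS$. Then $q$ is positive and unstable, so $G(q,\psi)>0$ for some admissible $\psi$. Summing many lattice translates of $\psi$ with disjoint supports, we make $G(q,\cdot)$ larger than $\Phi_\infty$. This contradicts Lemma \ref{lem:min}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:invading}]
If $(ii)$ fails, then some $v\in\Omega(u)$ and $x\in\R^N$ satisfy $\partial_tv(0,x)\leq0$ and $v(0)\notin\cS$. This contradicts Lemmas \ref{lem:dicho} and \ref{lem:stat}.

For $(i)$, apply Theorem \ref{th:terrace} to $(k_n)$. The fronts are stacked and their platforms lie in the finite set $\cS$. So there are finitely many of them, $v_1,\dots,v_K$, which we number in order of time.

Fix $R\geq\sqrt N$ and a small $\eps>0$. We claim that, for $S$ and $n$ large, $u(t,k_n+\cdot)$ is $\eps$-close in $L^\infty(B_R)$ to an element of $\cS$ whenever
\begin{equation}\label{away}
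t\geq0\qquad\text{and}\qquad|t-t_n^j|\geq S\quad\text{for all }j.
\end{equation}
Otherwise, this fails along a subsequence at times $s_n$ with $|s_n-t_n^j|\to+\infty$ for all $j$. Since $u(t,x)\to0$ as $|x|\to\infty$, locally uniformly in $t\geq0$, we have $s_n\to+\infty$. This contradicts Theorem \ref{th:terrace}$(iii)$ and Lemma \ref{lem:stat}.

The set \eqref{away} consists of $K+1$ intervals. If $\eps$ is small, the nearby element of $\cS$ is unique, hence constant on each interval by continuity. It is $0$ on the first interval, and $\ol p$ on the last one by invasion. For $S$ and $n$ large, it is $v_j^-$ at time $t_n^j-S$ and $v_j^+$ at time $t_n^j+S$. Therefore
$$v_1^-=0,\qquad v_j^+=v_{j+1}^-\quad(1\leq j<K),\qquad v_K^+=\ol p .$$
For large $S$, the expression in $(i)$ is thus at most $2\eps$ on the set \eqref{away}. On the remaining intervals it tends to $0$ by Theorem \ref{th:terrace}$(i)$. As $\eps$ is arbitrary, the proof is complete.
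\end{proof}

\section{All localised solutions under Assumption \ref{ass:nopin}}\label{sec:class}

Throughout this section, Assumption \ref{ass:nopin} holds and $0\leq u\leq\ol p$ is a localised solution. All steady states are taken between $0$ and $\ol p$. The semistable ones are then exactly the elements of $\cS$. We set
$$\cS_u:=\cS\cap\Omega(u).$$
By Lemma \ref{lem:basic}$(iii)$, the upper platform of any front in $\Omega(u)$ belongs to $\cS_u$.

\subsection{Defects}

For a bounded function $y$ and $k\in\Z^N$, let
$$\operatorname{dist}_k(y):=\min_{q\in\cS}\|y-q\|_{L^\infty(k+[-1,1]^N)}.$$
Fix $\delta>0$ so small that distinct elements of $\cS$ are at distance more than $4\delta$ in $L^\infty$, and that each $q\in\cS$ is the only steady state within distance $2\delta$ of $q$. Two adjacent cubes $k+[-1,1]^N$ share a periodicity cell. So a steady state $V$ with $\operatorname{dist}_k(V)\leq2\delta$ for all $k$ is close to the same $q$ on all cubes, and hence belongs to $\cS$.

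Let $\cK$ be the set of steady states $V$ with $\operatorname{dist}_0(V)\geq\delta$. It is compact in $C^1_{loc}$, and its elements are positive and unstable. There are therefore $R,\kappa>0$ such that each $V\in\cK$ has the following properties:
\begin{enumerate}
\item[(K1)] $\operatorname{dist}_k(V)>2\delta$ for some $k\in\Z^N$ with $|k|\leq R$;
\item[(K2)] the principal Dirichlet eigenvalue of $\cA+\partial_uf(x,V)$ in $B_R$ is larger than $\kappa$;
\item[(K3)] $G(V,\psi)>\kappa$ for some admissible $\psi<V$ supported in $B_R$.
\end{enumerate}
Indeed, each $V\in\cK$ satisfies them for some $R$ and $\kappa$, and they are open conditions.

Next, there is $\sigma>0$ such that
\begin{equation}\label{sigma}
\partial_tv(0,0)>\sigma\quad\text{for every front }v\in\Omega(u)\text{ with }\operatorname{dist}_0(v(0))\geq\delta .
\end{equation}
Otherwise, by Lemma \ref{lem:dicho}, a sequence of such fronts would converge to an element of $\cK$. By (K3), their profiles would not all be minimal from below, against Lemma \ref{lem:min}.

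We call $(t,k)\in[1,\infty)\times\Z^N$ a {\em defect} if
$$\operatorname{dist}_k(u(t))\geq\delta\qquad\text{and}\qquad\partial_tu(t,k)\leq\sigma .$$
By \eqref{sigma} and Lemma \ref{lem:dicho},
\begin{equation}\label{defK}
\text{every limit solution along a sequence of defects belongs to }\cK .
\end{equation}

\begin{lem}\label{lem:defects}
The following hold.
\begin{enumerate}[$(i)$]
\item The number of defects at time $t$ stays bounded as $t\to+\infty$.
\item For each $S>0$ there is $T_S$ such that, if $(t,k)$ is a defect and $t\geq T_S$, then there are defects $(t\pm S,k^\pm)$ with $|k^\pm-k|\leq R$.
\item Defects satisfy $|k|=o(t)$ as $t\to+\infty$.
\item If $V\in\Omega(u)$ is a steady state, then any limit of $V(k_n+\cdot)$, with $k_n\in\Z^N$ and $|k_n|\to\infty$, belongs to $\cS_u$.
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ By \eqref{defK} and (K3), for large $t$ each defect $(t,k)$ provides a function $\psi$, admissible for $w(t)$ and supported in $B_R(k)$, with $G(w(t),\psi)>\kappa$. These gains add up over disjoint balls, and their sum is at most $\Phi(t)$, which is bounded.

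$(ii)$ Along any sequence of defects with $t_n\to+\infty$, the limit solution is stationary and satisfies (K1). This gives the required defects at times $t_n\pm S$ for large $n$, and the statement follows by contradiction.

$(iii)$ Fix $S$. By Lemma \ref{lem:split}, we may take $T_S$ so large that the defects with $t\in[T_S-S,T_S]$ lie in a bounded set. Going backwards in time by means of $(ii)$, we get $|k|\leq C_S+Rt/S$ for every defect with $t\geq T_S$. Since $S$ is arbitrary, the claim follows.

$(iv)$ Let $V$ be the limit along $(t_n,l_n)$. If $\operatorname{dist}_k(V)>\delta$, then $(t_n,l_n+k)$ is a defect for large $n$. By $(i)$, this happens for finitely many $k$. So any limit $W$ of translates of $V$ at infinity satisfies $\operatorname{dist}_k(W)\leq\delta$ for all $k$. Thus $W\in\cS$, and also $W\in\Omega(u)$.
\end{proof}

\subsection{The selected state}

\begin{lem}\label{lem:seed}
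Let $q\in\cS_u$ with $q\not\equiv0$. There is a solution $U_q$, depending only on the equation and on $q$, which has a continuous, compactly supported initial datum $0\leq U_q(0)<q$ and increases to $q$ as $t\to+\infty$. Moreover $u(t)\geq U_q(t-\tau)$ for some $\tau>0$ and all $t\geq\tau$.
\end{lem}

\begin{proof}
For $\ell>0$, let $z_\ell$ minimise $E$ among the functions $z\in H^1_0(B_\ell)$ with $0\leq z\leq q$. Since $0$ and $q$ are solutions, $z_\ell$ solves the stationary equation in $B_\ell$. By the strong maximum principle, $z_\ell<q$, and either $z_\ell\equiv0$ or $z_\ell>0$ in $B_\ell$. In the latter case, the second variation of $E$ at $z_\ell$ is nonnegative on $C_c^\infty(B_\ell)$. So, along a sequence $\ell\to\infty$, the functions $z_\ell$ converge in $C^1_{loc}$ to a semistable state $q'\leq q$. In particular $q'\in\cS$.

We show that $q'=q$. Let $\zeta$ be a cut-off function, with $0\leq\zeta\leq1$ and $|\nabla\zeta|\leq2$, equal to $1$ in $B_\rho$ and to $0$ outside $B_{\rho+1}$. Comparing $z_\ell$ with $z_\ell+\zeta(q-z_\ell)$ and letting $\ell\to\infty$, we get
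$$|B_\rho|\big(\ol E(q)-\ol E(q')\big)+O(\rho^{N-1})\geq0 .$$
On the other hand, $q\in\Omega(u)$, so Lemma \ref{lem:min} gives
$$|B_\rho|\big(\ol E(q)-\ol E(q')\big)+O(\rho^{N-1})=G\big(q,\zeta(q-q')\big)\leq\Phi_\infty .$$
Letting $\rho\to\infty$ yields $\ol E(q)=\ol E(q')$. Hence $q'=q$ by Assumption \ref{ass:nopin}.

We can therefore fix $\ell$ such that $z_\ell\not\equiv0$ and $z_\ell>q-\delta$ on $[-1,1]^N$. Extended by $0$, this function is a subsolution but not a solution. So the solution $U_q$ with initial datum $z_\ell$ is strictly increasing in time. Its limit belongs to $\cS$ by Lemma \ref{lem:basic}$(iii)$ and lies between $z_\ell$ and $q$. Hence it is $q$.

Finally, since $q\in\Omega(u)$, the solution $u$ lies at some time above a lattice translate of $z_\ell$. By comparison, $\liminf_{t\to+\infty}u(t)\geq q$ locally uniformly. Thus $u(\tau)\geq z_\ell$ for some $\tau$, and we conclude by comparison again.
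\end{proof}

Let $V$ be a limit solution along a sequence $(t_n,0)$. It is stationary by \eqref{locdiss}, and it lies above all elements of $\cS_u$ by Lemma \ref{lem:seed}. The same is true of its limits at infinity, which belong to $\cS_u$ by Lemma \ref{lem:defects}$(iv)$. Hence {\em $\cS_u$ has a largest element $p$}. This is the selected state. We set $U:=U_p$, with $U\equiv0$ if $p\equiv0$.

For some $T$, we have $U(T,\cdot)\geq U(0,\cdot+k)$ for all $k\in\Z^N$ with $|k|\leq1$. Iterating, $U(t+jT,x)\geq U(t,x+k)$ whenever $|k_1|+\dots+|k_N|\leq j$. Consequently, there is $c>0$, depending only on $U$, such that
\begin{equation}\label{cone}
\lim_{t\to+\infty}\ \sup_{|x|\leq3ct}|U(t,x)-p(x)|=0 .
\end{equation}

\begin{lem}\label{lem:zones}
Let $v$ be a limit solution of $u$ along $(t_n,k_n)$, with $k_n\in\Z^N$.
\begin{enumerate}[$(i)$]
\item If $\limsup|k_n|/t_n\leq2c$, then $v$ is $p$ or a ground state above $p$.
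\item If $\liminf|k_n|/t_n>0$, then $v\leq p$.
\end{enumerate}
\end{lem}

\begin{proof}
If $v$ is a front, then $v<v^+\leq p$, because $v^+\in\cS_u$.

In case $(i)$, we have $v\geq p$ by \eqref{cone} and Lemma \ref{lem:seed}. So $v$ is a steady state. Its limits at infinity belong to $\cS_u$ and lie above $p$, hence they are equal to $p$. We conclude by the strong maximum principle.

In case $(ii)$, we may assume that $v$ is a steady state. If $v\notin\cS$, then $(t_n,k_n+k)$ is a defect for some fixed $k$ and all large $n$. This contradicts Lemma \ref{lem:defects}$(iii)$. So $v\in\cS_u$, and $v\leq p$.
\end{proof}

\subsection{Conclusion under Assumption \ref{ass:nopin}}

The supersolution in Step 2 below is of the type introduced by Fife and McLeod \cite{FM}, with perturbations by principal eigenfunctions as in \cite{GR}. The use of instability to separate ordered solutions in Step 3 is in the spirit of \cite{P11}.

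\begin{proof}[Proof of Theorem \ref{th:class}]
We prove $(ii)$, $(i)$ and $(iii)$ in this order.

\Step{1}{The inner region.}
Let $t_n\to+\infty$. By Lemma \ref{lem:defects}, there are boundedly many defects at time $t_n$, all at distance $o(t_n)$ from the origin. Up to a subsequence, we can choose among them points $k_n^1,\dots,k_n^I$ whose mutual distances diverge, and such that every defect at time $t_n$ stays at bounded distance from one of them. We may also assume that $u(t_n,k_n^i+\cdot)\to V_i$. By \eqref{defK} and Lemma \ref{lem:zones}$(i)$, each $V_i$ is a ground state above $p$.

Let $|x_n|\leq ct_n$. We check that the expression in $(ii)$ tends to $0$ at $x_n$, arguing along subsequences. If $x_n-k_n^i$ is bounded for some $i$, this follows from the definition of $V_i$ and the decay of the other $V_l-p$. Otherwise, $x_n$ moves away from all defects. A limit solution along $t_n$ and lattice points nearest to $x_n$ is then stationary by Lemma \ref{lem:zones}$(i)$, and it satisfies $\operatorname{dist}_k\leq\delta$ for all $k$. So it is periodic, and therefore equal to $p$. This proves $(ii)$.

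\Step{2}{The outer region.}
The lower bound in $(i)$ is given by Lemma \ref{lem:seed}. If $p\equiv0$, the upper bound follows from Lemma \ref{lem:zones}$(ii)$. Assume then that $p>0$. For $q\in\cS$, let $\vp_q\geq1$ be a periodic principal eigenfunction:
$$\cA\vp_q+\partial_uf(x,q)\vp_q=-\mu_q\vp_q,\qquad\mu:=\min_{q\in\cS}\mu_q>0 .$$

We first estimate $u-U$ on $|x|=ct$. By \eqref{cone} and Lemma \ref{lem:zones}, both $u$ and $U$ tend to $p$ uniformly in the region $ct/2\leq|x|\leq2ct$. In this region, for $t$ larger than some $t_1$, their difference solves a linear equation whose zero order coefficient is at most $\partial_uf(x,p)+\mu/2$. For small $\beta>0$, the function
$$\|\ol p\|_\infty\,\vp_p(x)\Big(e^{-\beta c(t-t_1)}+e^{\beta(ct/2-|x|)}+e^{\beta(|x|-2ct)}\Big)$$
is a supersolution of that equation, and it dominates $u-U$ on the parabolic boundary. Hence, for some $\nu\in(0,\mu/2)$,
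\begin{equation}\label{lateral}
u(t,x)\leq U(t,x)+Ce^{-\nu t}\qquad\text{for }t\geq t_1,\ |x|=ct .
\end{equation}

Next we glue the eigenfunctions along $U$. Let $\varrho\geq0$ be smooth, supported in a ball $B_{R'}$, and at least $1$ on $[0,1]^N$. Set $h_q(t,\cdot):=\varrho*(U(t)-q)^2$. There is $\theta>0$ such that $h_q+h_{q'}\geq\frac12\varrho*(q-q')^2\geq5\theta$ whenever $q\neq q'$. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,\theta]$ and to $0$ on $[2\theta,\infty)$. Define
$$\Psi:=1+\sum_{q\in\cS}\chi(h_q)(\vp_q-1)\geq1 .$$
At most one term of the sum is nonzero at each point. The functions $\Psi$, $\partial_t\Psi$ and $\cA\Psi$ are bounded for $t\geq1$.

For parameters $M\geq1$, $\eps_1\in(0,1/M]$ and $s_0\geq t_0\geq t_1$, set
$$\eps(t):=\eps_1e^{-\nu(t-t_0)},\qquad s(t):=s_0+\int_{t_0}^t\big(1+M\eps(\xi)\big)\,d\xi,$$
$$\ol u(t,x):=U(s(t),x)+\eps(t)\Psi(s(t),x).$$
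With $U$ and $\Psi$ evaluated at $(s(t),x)$, we have for $t\geq t_0$
\begin{equation}\label{super}
\partial_t\ol u-\cA\ol u-f(x,\ol u)=\eps(t)\Big(M\partial_tU+\big[s'\partial_t\Psi-\cA\Psi-\nu\Psi-\partial_uf(x,\xi)\Psi\big]\Big),
\end{equation}
for some $\xi$ between $U$ and $U+\eps(t)\Psi$. Since $1\leq s'\leq2$, the square bracket is bounded by a constant $C_0$ which does not depend on the parameters.

Fix a small $\eps_0>0$, and distinguish two cases.
\begin{itemize}
\item Suppose that $\|U(s(t))-q\|_{L^\infty(B_{R'}(x))}<\eps_0$ for some $q\in\cS$. Then $\Psi=\vp_q$ near $(s(t),x)$, and the bracket equals $\big(\mu_q-\nu+\partial_uf(x,q)-\partial_uf(x,\xi)\big)\vp_q$. This is nonnegative if $\eps_0$ and $\eps_1$ are small.
\item Otherwise, Theorem \ref{th:invading}$(ii)$ applies to $U$, with $p$ in place of $\ol p$. It gives $\partial_tU\geq\sigma_0$ for some $\sigma_0>0$ depending on $\eps_0$, provided that $t_0$ is large.
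\end{itemize}
Choosing $M\geq C_0/\sigma_0$, and then $\eps_1$ small, we see that \eqref{super} is nonnegative in both cases.

We now compare $u$ and $\ol u$ in the region $t\geq t_0$, $|x|\geq ct$. If $t_0$ is large, then $u\leq\ol u$ on $|x|=ct$, by \eqref{lateral} and because $s(t)\geq t$. By Lemmas \ref{lem:zones}$(ii)$ and \ref{lem:split}, we may also assume that $u(t_0,x)\leq p(x)+\eps_1/2$ for $|x|\geq ct_0$, and that $u(t_0,x)\leq\eps_1$ outside some ball. We then choose $s_0$ so large that $U(s_0)\geq p-\eps_1/2$ in that ball. This gives $u\leq\ol u$ at time $t_0$, hence in the whole region. Since $s(t)-t$ is bounded, $(i)$ follows after increasing $\tau$.

\Step{3}{Sharpness of the thresholds.}
Let $\hat u$ be as in $(iii)$. By Step 1, it is enough to show that $u$ has no defect at large times. Suppose the contrary.

We claim that $u$ and $\hat u$ have the same limit solutions along any sequence of defects of $u$. Call these limits $V\leq\hat V$. By Lemmas \ref{lem:defects}$(iii)$ and \ref{lem:zones}$(i)$, both are ground states above $p$, and $V\in\cK$. If they differ, then $V<\hat V$. Let $\phi$ be the eigenfunction in (K2), extended by $0$. For small $\eps>0$, the function $V+\eps\phi$ is a subsolution below $\hat V$, and it is not a solution. The solution issued from it increases strictly to some $W\in\cS$ with $p<V<W\leq\hat V$. This is impossible, because $W-p$ is periodic while $\hat V-p$ tends to $0$ at infinity. The claim is proved.

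The function $y:=\hat u-u$ is positive and bounded. It solves $\partial_ty=\cA y+by$, where $b:=\int_0^1\partial_uf(x,u+\xi y)\,d\xi$ is bounded. The Harnack inequality gives $c_0>0$ such that
\begin{equation}\label{harnack}
\min_{\ol B_R(k)}y(t+1,\cdot)\geq c_0\max_{\ol B_R(k)}y(t,\cdot)\qquad\text{for all }t\geq1,\ k\in\Z^N.
\end{equation}
Fix $S>2$ with $c_0^2e^{\kappa(S-2)/2}\geq2$. By the claim and \eqref{defK}, for every defect $(t,k)$ with $t$ large there is $V\in\cK$ such that
$$b(s,k+x)\geq\partial_uf(x,V(x))-\kappa/2\qquad\text{for }s\in[t,t+S],\ x\in B_R.$$
Let $\phi$ be the eigenfunction in (K2) for this $V$, with $\max\phi=1$. By \eqref{harnack} and comparison,
$$y(s,k+x)\geq c_0\,y(t,k)\,e^{\kappa(s-t-1)/2}\phi(x)\qquad\text{for }s\in[t+1,t+S],\ x\in B_R .$$
Lemma \ref{lem:defects}$(ii)$ provides a defect $(t+S,k^+)$ with $|k^+-k|\leq R$. Using \eqref{harnack} once more, we get
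$$y(t+S,k^+)\geq c_0^2e^{\kappa(S-2)/2}\,y(t,k)\geq2y(t,k).$$
Iterating this inequality contradicts the boundedness of $y$. The theorem is proved.
\end{proof}

\section{Discussion of the assumptions}\label{sec:discussion}

The hypotheses of Theorems \ref{th:terrace} and \ref{th:mono} cannot simply be dropped.
\begin{itemize}
\item The sign of $u$ matters. Replacing $u$ by $-u$ and $f(x,u)$ by $-f(x,-u)$ turns increasing fronts into decreasing ones.
\item The gradient structure matters. If $V$ is a ground state of a homogeneous equation, then $V(x-bt)$ is a travelling pulse of the equation with an additional constant drift $b$.
\item Mere decay at infinity is not enough. For $N\geq3$, Pol\'a\v cik and Yanagida \cite{PY} constructed homogeneous equations having positive, bounded solutions which decay at infinity uniformly in time, and whose $\omega$-limit sets contain functions that are not steady states. For these solutions \eqref{locdiss} fails.
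\end{itemize}

Some condition on pinning is needed in Theorem \ref{th:class}, since periodic media can block propagation in some directions and allow it in others \cite{DR}. We now check that Assumption \ref{ass:nopin} holds for a natural class of equations.

\begin{prop}\label{pro:examples}
Let $f_0\in C^1([0,1])$ have only nondegenerate zeros, with $f_0(0)=f_0(1)=0$, $f_0'(0)<0$ and $f_0'(1)<0$. Suppose that $\int_0^af_0$ takes distinct values at the distinct zeros $a$ such that $f_0'(a)<0$. Let $A$ and $f$ be periodic, with $f(\cdot,0)\equiv f(\cdot,1)\equiv0$. If $A$ is close enough to the identity in $C^1$, and $\partial_uf$ is uniformly close enough to $f_0'$ on $\R^N\times[0,1]$, then Assumption \ref{ass:nopin} holds with $\ol p\equiv1$.
\end{prop}

\begin{proof}
We use the following case of a theorem of Liu, Wang, Wei and Wu \cite[Theorem 1.4]{LWWW}. Let $f_0\in C^1(\R)$ have finitely many zeros, all nondegenerate, and suppose that $y''+f_0(y)=0$ has no bounded, nonconstant, semistable solution on $\R$. Then every bounded semistable solution of $\Delta V+f_0(V)=0$ in $\R^N$ is constant.

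Extend $f_0$ to $\R$ without new zeros. A bounded, nonconstant, semistable solution on $\R$ is monotone, by Sturm's comparison theorem. It would join two stable zeros with the same value of $\int_0^af_0$, which is excluded. So the theorem applies.

Now let $(A_n,f_n)$ converge to $(\mathrm{Id},f_0)$ as in the statement, and let $0\leq V_n\leq1$ be semistable steady states. Any limit of translates of $V_n$ is a semistable solution of the homogeneous equation, hence a stable zero of $f_0$. Since $\R^N$ is connected, a subsequence of $V_n$ converges uniformly to one such zero $a$. Near $a$, the function $\partial_uf_n$ is bounded from above by a negative constant. By the maximum principle, for large $n$ there is at most one steady state uniformly close to $a$. So $V_n$ is periodic and linearly stable, and its energy per cell tends to $-\int_0^af_0$. Thus, for all sufficiently small perturbations, the semistable states are periodic and linearly stable, and they have distinct energies per cell. This is Assumption \ref{ass:nopin}.
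\end{proof}

Some questions are not settled here. We do not prove that the fronts of Theorem \ref{th:invading} are planar pulsating fronts, and we do not expect this at the corners of the spreading shapes. We do not compute those shapes either: Theorem \ref{th:class} reduces that problem, for all localised data, to the single solution $U$. Finally, the ground states in Theorem \ref{th:class}$(ii)$ may depend on the sequence of times, and we do not decide whether they can drift to infinity.

\begin{thebibliography}{99}
\small

\bibitem{AAC} G.~Alberti, L.~Ambrosio and X.~Cabr\'e. On a long-standing conjecture of E.~De Giorgi: symmetry in 3D for general nonlinearities and a local minimality property. {\em Acta Appl. Math.} 65 (2001).

\bibitem{Aronson} D.~G. Aronson. Bounds for the fundamental solution of a parabolic equation. {\em Bull. Amer. Math. Soc.} 73 (1967).

\bibitem{DM10} Y.~Du and H.~Matano. Convergence and sharp thresholds for propagation in nonlinear diffusion problems. {\em J. Eur. Math. Soc.} 12 (2010).

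\bibitem{DM} Y.~Du and H.~Matano. Radial terrace solutions and propagation profile of multistable reaction-diffusion equations over $\R^N$. arXiv:1711.00952.

\bibitem{DP} Y.~Du and P.~Pol\'a\v cik. Locally uniform convergence to an equilibrium for nonlinear parabolic equations on $\R^N$. {\em Indiana Univ. Math. J.} 64 (2015).

\bibitem{DR} R.~Ducasse and L.~Rossi. Blocking and invasion for reaction-diffusion equations in periodic media. {\em Calc. Var. Partial Differential Equations} 57 (2018).

\bibitem{DGM} A.~Ducrot, T.~Giletti and H.~Matano. Existence and convergence to a propagating terrace in one-dimensional reaction-diffusion equations. {\em Trans. Amer. Math. Soc.} 366 (2014).

\bibitem{FP} E.~Feireisl and H.~Petzeltov\'a. Convergence to a ground state as a threshold phenomenon in nonlinear parabolic equations. {\em Differential Integral Equations} 10 (1997).

\bibitem{FM} P.~C. Fife and J.~B. McLeod. The approach of solutions of nonlinear diffusion equations to travelling front solutions. {\em Arch. Ration. Mech. Anal.} 65 (1977).

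\bibitem{GS} Th.~Gallay and S.~Slijep\v cevi\'c. Energy flow in formally gradient partial differential equations on unbounded domains. {\em J. Dynam. Differential Equations} 13 (2001).

\bibitem{GM} T.~Giletti and H.~Matano. Existence and uniqueness of propagating terraces. {\em Commun. Contemp. Math.} 22 (2020).

\bibitem{GR20} T.~Giletti and L.~Rossi. Pulsating solutions for multidimensional bistable and multistable equations. {\em Math. Ann.} 378 (2020).

\bibitem{GR} T.~Giletti and L.~Rossi. Stability of propagating terraces in spatially periodic multistable equations in $\R^N$. arXiv:2503.07128.

\bibitem{GH} E.~Grenier and F.~Hamel. Large time monotonicity of solutions of reaction-diffusion equations in $\R^N$. {\em J. Math. Pures Appl.} 112 (2018).

\bibitem{GHR} H.~Guo, F.~Hamel and L.~Rossi. Reaction-diffusion equations in periodic media: convergence to pulsating fronts. arXiv:2505.19726.

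\bibitem{LWWW} Y.~Liu, K.~Wang, J.~Wei and K.~Wu. On Dancer's conjecture for stable solutions with sign-changing nonlinearity. arXiv:2312.00998.

\bibitem{Moser} J.~Moser. Minimal solutions of variational problems on a torus. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 3 (1986).

\bibitem{MZ} C.~B. Muratov and X.~Zhong. Threshold phenomena for symmetric-decreasing radial solutions of reaction-diffusion equations. {\em Discrete Contin. Dyn. Syst.} 37 (2017).

\bibitem{P11} P.~Pol\'a\v cik. Threshold solutions and sharp transitions for nonautonomous parabolic equations on $\R^N$. {\em Arch. Ration. Mech. Anal.} 199 (2011).

\bibitem{P20} P.~Pol\'a\v cik. Propagating terraces and the dynamics of front-like solutions of reaction-diffusion equations on $\R$. {\em Mem. Amer. Math. Soc.} 264 (2020).

\bibitem{Prad} P.~Pol\'a\v cik. On bounded radial solutions of parabolic equations on $\R^N$: quasiconvergence for initial data with a stable limit at infinity. Available on the author's web page.

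\bibitem{PY} P.~Pol\'a\v cik and E.~Yanagida. Localized solutions of a semilinear parabolic equation with a recurrent nonstationary asymptotics. {\em SIAM J. Math. Anal.} 46 (2014).

\bibitem{Restrepo} D.~Restrepo. Convergence of semilinear parabolic flows with general initial data. arXiv:2603.00748.

\bibitem{Risler} E.~Risler. Global behaviour of bistable solutions for gradient systems in one unbounded spatial dimension. arXiv:1604.02002.

\bibitem{Rossi} L.~Rossi. Freidlin-G\"artner formula and asymptotic profile in reaction-diffusion equations. arXiv:2604.27556.

\bibitem{White} B.~White. The size of the singular set in mean curvature flow of mean-convex sets. {\em J. Amer. Math. Soc.} 13 (2000).

\bibitem{Z06} A.~Zlato\v s. Sharp transition between extinction and propagation of reaction. {\em J. Amer. Math. Soc.} 19 (2006).

\bibitem{Z17} A.~Zlato\v s. Propagation of reactions in inhomogeneous media. {\em Comm. Pure Appl. Math.} 70 (2017).

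\end{thebibliography}

\end{document}
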